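\documentclass[11pt]{amsart}
\usepackage[top=1.25in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
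\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Base loci and flips of the projectivized Hodge bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every genus, the stable base loci of the divisors $\kappa-t\eta$, $t\ge0$, on the projectivized Hodge bundle $\P\ov{\calH}_g$, and we prove that their sections form a finitely generated ring. This gives a complete minimal model program for $\P\ov{\calH}_g$ in which the strata of differentials are contracted one after another, in the order of their Eskin--Kontsevich--Zorich constants. The same results hold for quadratic differentials.
\end{abstract}

\maketitle

\section{Introduction}

For $g\ge2$, let $\ov{\calH}_g$ and $\ov{\calQ}_g$ be the vector bundles over $\ov{\M}_g$ with fibers $H^0(C,\omega_C^{\otimes k})$, for $k=1$ and $k=2$ respectively. We write $\E$ for either bundle and $P$ for the associated bundle of lines, $\P\ov{\calH}_g$ or $\P\ov{\calQ}_g$. Over smooth curves, $P$ is divided into strata according to the partition $\mu$ of $k(2g-2)$ given by the orders of the zeros. (For $k=2$ we do not remove the squares of abelian differentials.) The strata are the setting of Teichm\"uller dynamics. This paper concerns the part they play in the birational geometry of $P$.

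Korotkin and Zograf found the class of the divisor of differentials with a double zero \cite{KZ11,KZ13}. Gheorghita intersected it with Teichm\"uller curves to show that it is extremal in the pseudoeffective cone \cite{Ghe}. Extremality has since been proved for the divisor obtained by merging two zeros in any stratum \cite{Che22}, for an incidence divisor \cite{GT}, and for vertical boundary divisors of strata \cite{CDGM}. These results suggest that strata are exceptional loci of birational maps. Their proofs, however, only show that certain line bundles have few sections, whereas to construct the maps one must produce sections. Explicit contracted models are known for special strata, such as the hyperelliptic ones and some nonvarying ones of low genus, from deformations of curve singularities (see the survey \cite{CY}).

We construct the maps in every genus. Let $\eta=\calO_P(-1)$, let $\kappa=12\lambda-\delta$, and put
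\[ D_t=\kappa-\tfrac{t}{k}\,\eta,\qquad t\in\Q_{\ge0}. \]
This class is ample for small $t>0$. Let $(C,q)\in P$, and let $C'$ be the normalization of the union of the components on which $q$ is not identically zero. Regard $q$ as a meromorphic $k$-differential on $C'$. For $p\in C'$ set $\theta_p=1+\ord_p(q)/k$, and define
\begin{equation}\label{eq:T}
T(C,q)=\sum_{p\text{ over a smooth point}}\Big(\theta_p-\frac1{\theta_p}\Big)+\sum_{p\text{ over a node}}\theta_p .
\end{equation}
On the stratum of type $\mu$ we have $T=12\kappa_\mu$, where $\kappa_\mu$ is the combinatorial term in the Eskin--Kontsevich--Zorich formula for the sum of Lyapunov exponents \cite{EKZ}. We will see that the maximum of $T$ is its value on the principal stratum, which is
\[ w=3(g-1)\ \text{ for } k=1,\qquad w=\tfrac{10}{3}(g-1)\ \text{ for } k=2. \]

\begin{theorem}\label{thm:base}
For $0\le t\le w$, the stable base locus of $D_t$ is
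\[ \B(D_t)=\{(C,q)\in P \mid T(C,q)<t\}. \]
The class $D_t$ is big for $0<t<w$, has Iitaka dimension zero for $t=w$, and has no effective multiple for $t>w$.
\end{theorem}

Teichm\"uller curves already show that a stratum with $12\kappa_\mu<t$ lies in $\B(D_t)$ (Example~\ref{ex:teich}). The main content of the theorem is that sections exist at every point with $T\ge t$. We in fact construct a Zariski decomposition of $D_t$ with semiample positive part, which leads to our second theorem. Let $t_1<\dots<t_r=w$ be the values of $T$, and put $t_0=0$.

\begin{theorem}\label{thm:mmp}
The ring
\[ R=\bigoplus_{a,b\ge0}H^0\big(\ov{\M}_g,\ \kappa^{\otimes a}\otimes\Sym^b\E^\vee\big) \]
is finitely generated. For $0<t<w$, the map $\phi_t\colon P\dashrightarrow Y_t=\Proj\bigoplus_mH^0(P,mD_t)$ has the following properties.
\begin{enumerate}
\item[(a)] It is a birational contraction, regular on $\{T\ge t\}$ and an open embedding on $\{T>t\}$. It contracts a prime divisor if and only if $T\le t$ on that divisor.
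\item[(b)] It is independent of $t$ for $t_{i-1}<t<t_i$. For $0<i<r$ and small $\epsilon>0$ there are birational morphisms
\[ Y_{t_i-\epsilon}\longrightarrow Y_{t_i}\longleftarrow Y_{t_i+\epsilon}, \]
with $\eta$ relatively ample for the first and $-\eta$ relatively ample for the second.
\item[(c)] Two differentials on smooth curves with $T=t$ have the same image in $Y_t$ if and only if they lie in the same connected component of the same stratum.
\end{enumerate}
\end{theorem}

Thus the $Y_t$ form a terminating minimal model program for $-\eta$ with scaling by $\kappa$. For $k=1$ the divisors $\delta_i$ with $i\ge1$ are contracted at $t=3g-4$, and $\P\ov{\calH}_g(2,1^{2g-4})$ is contracted at $t=w-\frac13$. For $k=2$ the divisor $\P\ov{\calQ}_g(2,1^{4g-6})$ is contracted at $t=w-\frac16$, and when $g=2$ the divisor of squares is contracted at $t=3$. Every other step is an isomorphism in codimension one. In particular the two extremal divisors of \cite{Ghe} can be contracted.

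The elements of $R$ are vector-valued Teichm\"uller modular forms. Individual forms of this kind have been built from divisors on $P$ in \cite{vdGK}. For comparison, the full ring of vector-valued Siegel modular forms is not finitely generated even in genus two (see \cite{CFG}).

As in variation of GIT \cite{Tha}, the models $Y_t$ fit into a single variety with a $\C^*$-action. Its attracting sets recover the strata together with their connected components.

\begin{theorem}\label{thm:BB}
The coarse total space of $\E$ is an open subset of a normal projective variety $\mathcal A$, with complement of codimension at least two. The class $\kappa$ extends to an ample class on $\mathcal A$, and the scaling action of $\C^*$ extends to $\mathcal A$. Two nonzero differentials on smooth curves have the same limit $\lim_{c\to\infty}(C,cq)\in\mathcal A$ if and only if they lie in the same connected component of the same stratum.
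\end{theorem}

The proofs start from the picture of \cite{BCGGM}, in which a degenerating flat surface breaks into pieces of very different sizes. The class $\kappa$ is a weighted sum of the vanishing orders of these sizes, of total weight $w$, while $\eta$ sees only the largest piece. Keeping the smallest pieces, up to total weight $s$, defines a divisor $L_s$ on an alteration of $P$. We show that $L_{w-t}$ is the positive part of $D_t$.

The main step is to prove that $L_s$ is semiample. The basepoint-free theorem does not apply directly (Example~\ref{ex:tail}), and nef and big tautological classes can fail to be semiample in characteristic zero \cite{Kee}. We cut off the large pieces of the surface and replace them by poles. This surgery is canonical, so it gives sections on a whole neighborhood of the locus to be contracted, and these sections can be lifted one wall at a time. The direction matters: forgetting the small pieces instead gives a space which is not algebraic \cite{CW}.

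Our results concern the plane spanned by $\kappa$ and $\eta$. They do not determine the whole pseudoeffective cone of $P$, and Lemma~\ref{lem:exc} needs $k\le2$.

\section{Preliminaries}

We work over $\C$. Divisors have rational coefficients, $\sim$ denotes $\Q$-linear equivalence, and the parameters $s,t,\epsilon$ are rational. We write $f\asymp f'$ if both $f/f'$ and $f'/f$ are bounded. On $\ov{\M}_{g,n}$, the class $\kappa_1=12\lambda-\delta+\sum\psi_i$ is the pushforward of the square of the logarithmic dualizing class, and it is ample \cite{Cor}. On $\ov{\M}_{0,n}$ each $\psi_i$ is globally generated \cite{Kap}.

\subsection*{Types}
We consider $k$-differentials with only simple zeros on smooth projective curves that may be disconnected. The \emph{type} of such a differential records, for each connected component, the genus $g_\alpha$, the orders of the $n_\alpha$ poles, and the number $z_\alpha$ of zeros. We require $\chi_\alpha=2g_\alpha-2+n_\alpha+z_\alpha>0$ and put $\chi=\sum\chi_\alpha$. Only two kinds of type occur.
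\begin{itemize}
\item The \emph{holomorphic type} has one component, of genus $g$, and no poles.
\item In a \emph{polar type}, every component has a pole and every pole has order greater than $k$.
\end{itemize}
Let $\calS$ be the coarse moduli space of differentials of a given type, with nothing labeled. It is normal and irreducible. By Riemann--Roch, $\dim\calS=\chi$ for a polar type. For the holomorphic type, $\calS/\C^*$ is dense in $P$, and
\begin{equation}\label{eq:dim}
\dim P=\chi\ \text{ for } k=1,\qquad \dim P=\chi-1\ \text{ for } k=2 .
\end{equation}

\subsection*{Scales}
Fix a type. Choose a finite Galois extension $K$ of $\C(\calS/\C^*)$ over which a generic pair $(C,q)$ is defined, together with its components, zeros and poles. After enlarging $K$, there is a smooth projective variety $X$ with function field $K$ over which $C$, marked by its zeros and poles, extends to a family $\calC\to X$ of disjoint unions of stable pointed curves. Then $q$ is a rational section of $\omega_{\calC/X}^{\otimes k}$. Let $X^\circ$ be a dense open set on which $(C_x,q_x)\in\calS$.

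Let $v$ be a vertex of the dual graph of $C_x$, with component $C_v$. Choose a local section of $\calC\to X$ through a smooth unmarked point of $C_v$, and a fiber coordinate $z$ along it. The value $u_v$ of $q/dz^k$ on this section is a meromorphic germ at $x$, which we call the \emph{scale} of $v$. Put
\[ \xi_v=\tfrac1k\dv u_v . \]
The half-edges at $v$ are the marked points and the branches of nodes on $C_v$. Let $n_v$ be their number, $g_v$ the geometric genus, and $\chi_v=2g_v-2+n_v$. The next lemma is standard (compare \cite{BCGGM}).

\begin{lemma}\label{lem:scale}
The scale $u_v$ is well defined up to a unit, and $q/u_v$ restricts to a nonzero $k$-differential on $C_v$ with the prescribed zeros and poles away from the nodes. For a half-edge $h$ at $v$ put $\theta_h=1+\ord_h(q/u_v)/k$, so that $\sum_h\theta_h=\chi_v$. If half-edges $h$ at $v$ and $h'$ at $v'$ form a node with local equation $yz=\tau$, then
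\begin{equation}\label{eq:edge}
\theta_{h'}=-\theta_h,\qquad \xi_{v'}=\xi_v+\theta_h\dv\tau .
\end{equation}
\end{lemma}

\begin{proof}
Apart from the marked sections, the divisor of $q$ is vertical. Near a smooth point of $C_x$ its vertical part is therefore the pullback of a germ of a divisor at $x$. This germ is locally constant on the connected set $C_v\setminus\{\text{nodes}\}$, which gives the first claim.

Let $y$ be the coordinate on the branch $h$. In each nearby fiber over $X^\circ$, the function $q/\big(u_vy^{k\theta_h}(dy/y)^k\big)$ has no zeros and has winding number zero on the annulus $|y|,|z|\le\epsilon$. Write it as $\exp(A(y)+B(z))$ with power series $A,B$ and $B(0)=0$. Near $|y|=\epsilon$ the function is a unit, and near $|z|=\epsilon$ it is a unit times a function on $X$. Cauchy's formula on these two circles shows that $A$ and $B$ extend holomorphically over $x$. So the function is a unit at the node, and substituting $y=\tau/z$ gives \eqref{eq:edge}.
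\end{proof}

After enlarging $K$ and blowing up, there are finitely many global sections of $\calC\to X$ such that every component of every fiber meets one of them at a smooth unmarked point. Principalize the fractional ideals generated by the values of $q$ on pairs of these sections. We may then assume that \emph{at every $x\in X$ the germs $\xi_v$ are totally ordered}, and we call such an $X$ a \emph{model}. Further extensions of $K$ and blowups again give models.

We say that $v$ is \emph{lower} than $v'$ if $\xi_v-\xi_{v'}$ is effective and nonzero at $x$. This groups the vertices into \emph{levels}. By \eqref{eq:edge}, an edge leads upward from a half-edge with $\theta_h<0$. The germs $\xi_v$ of the top level glue to a divisor $\xi_\top$ on $X$, and we write $u_\top$ for a corresponding scale.

\subsection*{Weights}
A \emph{tail} of $C_x$ is a connected subcurve of arithmetic genus zero which either has no poles and meets the rest of $C_x$ in one node, or is a connected component with exactly one pole. We call that branch of the node, or that pole, the \emph{exit} of the tail. A half-edge is \emph{soft} if it is a zero, an exit, or the branch opposite to an exit. Otherwise it is \emph{hard}. The \emph{weight} of $v$ is
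\begin{equation}\label{eq:weight}
w_v=\chi_v-\sum_{h\text{ soft}}\frac1{\theta_h}=\sum_{h\text{ soft}}\Big(\theta_h-\frac1{\theta_h}\Big)+\sum_{h\text{ hard}}\theta_h ,
\end{equation}
where $h$ runs over the half-edges at $v$. The exit of a tail with $m$ zeros has $\theta=-(1+m/k)$, so $w_v$ depends only on the stable pointed curve.

\begin{lemma}\label{lem:weight}
The weights are positive, and they add up when vertices merge at a nearby point of $X$. A vertex of the top level either carries a pole or remains a component after the zeros are forgotten and the curve is stabilized.
\end{lemma}

\begin{proof}
We have $w_v=2g_v-2+\#\{\text{hard }h\}+\sum_{\text{soft}}(1-1/\theta_h)$. Suppose that $v$ is not in a tail. Then its soft half-edges have $\theta_h>1$, and $2g_v-2+\#\{\text{hard }h\}\ge0$. In case of equality, stability provides a soft half-edge, so $w_v>0$. If $v$ is in a tail, it has at least two soft half-edges with $\theta=1+a_i>1$, and one exit with $\theta=-1-\sum a_i$. Then
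\[ w_v=\sum\frac{a_i}{1+a_i}-\frac{\sum a_i}{1+\sum a_i}>0 . \]
When a node is smoothed, the contributions of its two branches to \eqref{eq:weight} cancel, and the other half-edges keep their softness and their $\theta_h$. This gives additivity.

A vertex that disappears when the zeros are forgotten either lies in a tail or is rational with exactly two hard half-edges. In the second case $\sum_{\text{hard}}\theta_h=-\sum_{\text{soft}}(\theta_h-1)<0$. So in both cases some half-edge has $\theta_h<0$, and it is a pole or leads upward.
\end{proof}

The total weight $w=\sum_vw_v$ thus depends only on the type.

For the holomorphic type, $q/u_\top$ is regular in codimension one on the family obtained by forgetting the zeros, hence regular. On a fiber it is nonzero exactly on the components of the top level. We obtain a generically finite surjection $\pi\colon X\to P$. Comparing \eqref{eq:T} with \eqref{eq:weight}, we find
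\begin{equation}\label{eq:pi}
\pi^*\eta\sim k\,\xi_\top,\qquad T(\pi(x))=\text{the weight of the top level of }C_x .
\end{equation}
In particular $w$ agrees with the number in the introduction, and $T\le w$.

\section{The divisors $L_s$}

In this section $X$ is a model of any type. For $0\le s\le w$, define a divisor near $x\in X$ by
\[ L_s=\max\Big\{\sum_va_v\xi_v\ \Big|\ 0\le a_v\le w_v,\ \sum_va_v=s\Big\}. \]
The maximum is attained by filling the levels from the bottom up. Since weights are additive, these germs glue to a divisor on $X$. The map $s\mapsto L_s$ is concave and piecewise affine, with $L_0=0$. For $0<b<w$ let $F_b$ be the drop of its derivative at $b$, so that
\begin{equation}\label{eq:break}
2L_b=L_{b+\epsilon}+L_{b-\epsilon}+\epsilon F_b\qquad\text{for small }\epsilon>0 .
\end{equation}
The divisor $F_b$ is effective. A point $x$ lies in $\Supp F_b$ exactly when the vertices of $C_x$ up to some level have total weight $b$. We call $b$ a \emph{break} if $F_b\ne0$. There are finitely many breaks, and integrating the derivative from $s$ to $w$ gives
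\begin{equation}\label{eq:zariski}
L_w-(w-s)\,\xi_\top=L_s+\sum_{b>s}(b-s)F_b .
\end{equation}

Forgetting the zeros maps $X$ to $\prod\ov{\M}_{g_\alpha,n_\alpha}$, where we omit the factors with $(g_\alpha,n_\alpha)=(0,1)$ or $(0,2)$. We write $\kappa$ for the pullback of the sum of the classes $\kappa_1$ of the factors. The following relation is in the spirit of those in \cite{KZ11,Che19,CMZ22}.

\begin{lemma}\label{lem:kappa}
We have $L_w\sim\kappa$.
\end{lemma}

\begin{proof}
Let $\sigma_h$ be a marked section and $v(h)$ the vertex which carries it. The leading coefficient of $q$ along $\sigma_h$ gives
\begin{equation}\label{eq:psi}
\theta_h\psi_h\sim\xi_{v(h)} .
\end{equation}
The logarithmic dualizing class of $\calC/X$ is equivalent to $\sum\theta_h\sigma_h+V$, where $V$ is vertical and equals the pullback of $\xi_v$ along $C_v$. This class is trivial on each $\sigma_h$ and has degree $\chi_v$ on $C_v$. Hence $\kappa_1(\calC/X)\sim\sum\chi_v\xi_v$.

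Split the boundary class of $\calC/X$ as $\delta_{\rm soft}+\delta_{\rm hard}$. By \eqref{eq:edge}, a soft node contributes $-\xi_v/\theta_h-\xi_{v'}/\theta_{h'}$ to $\delta_{\rm soft}$. Therefore, with sums over marked points,
\[ L_w=\sum_vw_v\xi_v\sim\kappa_1(\calC/X)-\sum_{h\text{ soft}}\psi_h+\delta_{\rm soft}\sim12\lambda-\delta_{\rm hard}+\sum_{h\text{ hard}}\psi_h . \]
We evaluate the right side on each connected component. If $(g_\alpha,n_\alpha)$ is stable, it is the pullback of $\kappa_1=12\lambda-\delta+\sum\psi$. Indeed, the boundary divisors on which a pole $h$ bubbles off with some zeros are added once to the pullback of $\delta$ and once to that of $\psi_h$. For $(0,1)$ nothing is hard, and we get zero. For $(0,2)$ we get zero because the sum of the two cotangent classes at the poles is the sum of the boundary divisors separating them.
\end{proof}

\begin{lemma}\label{lem:start}
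The divisor $L_s$ is semiample for all $s\le w$ close enough to $w$.
\end{lemma}

\begin{proof}
For small $\epsilon$ we have $L_{w-\epsilon}\sim\kappa-\epsilon\xi_\top$. Semiampleness can be checked on a model dominating $X$. So we may assume that the forgetful map factors through a projective variety $M$ which is finite over $\prod\ov{\M}_{g_\alpha,n_\alpha}$ and carries the stable family $\calC'$. As $\kappa$ is ample on $M$, it is enough to show that $-\xi_\top$ is semiample over $M$. Given $x\in X$, we construct a section of a multiple of $-\xi_\top$ which is defined near the whole fiber of $X\to M$ through $x$ and is nonzero at $x$. Let $v$ be a top vertex at $x$. By Lemma~\ref{lem:weight} there are two cases.

Suppose that $v$ survives in $\calC'$. Take a local section of $\calC'\to M$ through a general point of $C_v$, and let $f$ be the value of $q$ along it. On $\calC'\times_MX$, the differential $q/u_\top$ is regular away from the poles. So $f/u_\top$ is holomorphic along the fiber, and it is nonzero at $x$.

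Suppose instead that $v$ carries a pole $p$. The divisor $\xi_{v(p)}-\xi_\top$ is effective and misses $x$, and $-\xi_{v(p)}\sim|\theta_p|\psi_p$ by \eqref{eq:psi}. It thus suffices to show that $\psi_p$ is semiample over $M$. On a component of genus zero, $\psi_p$ is globally generated. Otherwise choose a fiber coordinate $z$ on $\calC'$ centered at $p$, and expand
\[ q=c\,z^{k\theta_p}(1+b_1z+b_2z^2+\cdots)(dz/z)^k . \]
Near any point of the fiber, let $z_1,\dots,z_j$ be the coordinates of the zeros which tend to $p$. The series in parentheses is $\prod(1-z/z_i)$ times a unit equal to $1$ at $z=0$. If $N$ is the total number of zeros, it follows that
\[ \max\big(1,|b_1|,\dots,|b_N|^{1/N}\big)\asymp\max\big(1,|z_1|^{-1},\dots,|z_j|^{-1}\big). \]
The line bundle $\psi_p$ of $\calC/X$ is generated by $dz$ if $j=0$, and by $dz/z_i$ for a smallest $z_i$ otherwise. Hence $dz,\ b_1dz,\ \dots,\ b_Ndz^N$ are holomorphic sections of powers of $\psi_p$ with no common zero.
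\end{proof}

We will need this lemma in a form that does not mention $X$. Let $C_0$ be a stable curve marked by zeros and poles, arising as a limit of curves in $\calS$. Choose sections and fiber coordinates as above on its versal deformation. They define scales $u_v(C,q)$ for all $(C,q)\in\calS$ with $C$ in this deformation. Put
\[ \Phi_s=\min\Big\{\prod_v|u_v|^{a_v}\ \Big|\ 0\le a_v\le w_v,\ \sum_va_v=s\Big\}. \]
The same formula defines $\Phi_s$ near any point of $X$. If $kmL_s$ is integral, then holomorphic functions $f_i$ on $X^\circ$ near that point extend to generating sections of $kmL_s$ exactly when $\max|f_i|\asymp\Phi_s^{-m}$.

\begin{cor}\label{cor:functions}
For $s\le w$ close enough to $w$, there are a sufficiently divisible $m>0$ and finitely many regular functions $f_i$ on $\calS$, homogeneous of degree $-ms$ in $q$, such that for every $C_0$
\[ \max_i|f_i(C,q)|\asymp\Phi_s(C,q)^{-m}\qquad\text{for all $(C,q)\in\calS$ with $C$ near $C_0$.} \]
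\end{cor}

\begin{proof}
Let $h_i\in K$ generate $kmL_s$. The map $X^\circ\times\C^*\to\calS$, $(x,c)\mapsto(C_x,cq_x)$, is dominant and generically finite, say of degree $e$. Since $X$ is proper, the functions $c^{-ms}h_i$ satisfy the required estimate at all points lying over a neighborhood of $C_0$. Let $f_{ij}$ be the $j$th elementary symmetric function of the $e$ conjugates of $c^{-ms}h_i$. These are homogeneous rational functions on $\calS$, and $\max_{i,j}|f_{ij}|^{1/j}\asymp\Phi_s^{-m}$ on a dense open set. They are locally bounded, hence regular, and the estimate holds everywhere by continuity. The functions $f_{ij}^{e!/j}$ satisfy the statement with $e!\,m$ in place of $m$.
\end{proof}

\section{The semiampleness of $L_s$}

From now on $X$ is a model of the holomorphic type. Our goal is Theorem~\ref{thm:semiample}. We begin with the uniqueness statement which makes the surgery canonical.

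A \emph{cap} is a closed disc with a $k$-differential which has no zeros and exactly one pole, interior and of order greater than $k$, such that the boundary is smooth and strictly concave in the flat metric. A \emph{completion} of a compact bordered surface with a $k$-differential is a closed surface with a meromorphic $k$-differential obtained by attaching a cap to each boundary circle.

\begin{lemma}\label{lem:cap}
Any two completions of the same bordered surface are isomorphic.
\end{lemma}

\begin{proof}
Let $\Delta$ be a cap with pole $p$. The flat metric on $\Delta\setminus p$ is complete. A geodesic leaving $\partial\Delta$ orthogonally is a leaf of a directional foliation, so it does not cross itself. If it returned to $\partial\Delta$, it would cut off a disc not containing $p$. That disc would be bounded by a geodesic and a concave arc, with exterior angles $\pi/2$ and at most $\pi$. This contradicts the Gauss--Bonnet formula.

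So the normal exponential map $\partial\Delta\times[0,\infty)\to\Delta\setminus p$ is defined, and it sends interior to interior. It is a local isometry for the complete metric $(1+\gamma(\sigma)\ell)^2d\sigma^2+d\ell^2$, where $\gamma>0$ is the absolute geodesic curvature of $\partial\Delta$. Hence it is a covering, and looking at the boundary shows that it has degree one. The cap is thus determined by $\gamma$. The identity of the bordered surface therefore extends to an orientation preserving isometry of the two completions. This map is holomorphic, and it preserves the differentials by analytic continuation.
\end{proof}

Let $b$ be a break and $x\in\Supp F_b$. The lowest levels of total weight $b$ form a subcurve $C_x^\perp$. We mark as poles the branches at which it meets the rest of $C_x$. They have $\theta_h<0$, so their orders exceed $k$. Thus $C_x^\perp$ is a disjoint union of stable pointed curves, and its arithmetic genera and pole orders define a polar type.

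Every vertex of $C_x^\perp$ has the same weight in $C_x^\perp$ as in $C_x$. Indeed, in a tail the levels decrease away from the exit. So a tail of $C_x$ whose exit lies on $C_x^\perp$ is contained in $C_x^\perp$, and these are exactly the tails of $C_x^\perp$. In particular the polar type has total weight $b$.

At nearby points of $\Supp F_b$, the nodes joining $C_x^\perp$ to the rest of the curve persist. The polar type is therefore constant on each connected component $Z$ of $\Supp F_b$. We denote its moduli space by $\calS^\perp$.

\begin{prop}\label{prop:local}
Every $x\in Z$ has an analytic neighborhood $U_x\subset X$ and a holomorphic map $\rho_x\colon U_x\cap X^\circ\to\calS^\perp$ with the following property. Let $s\le b$ be close enough to $b$, and let $f_i$ be the functions of Corollary~\ref{cor:functions} for $\calS^\perp$. Then the $f_i\circ\rho_x$ glue to holomorphic sections which generate $kmL_s$ on a neighborhood of $Z$.
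\end{prop}

\begin{proof}
\textit{Construction.} Let $h$ be a pole of $C_x^\perp$ at a vertex $v$, and put $\theta=\theta_h<0$. By the normal form at a pole \cite[Section 3]{BCGGM19}, there is a coordinate $z$ on $C_v$ centered at $h$ in which
\[ q/u_v=(z^\theta+r_0)^k(dz/z)^k, \]
where $r_0=0$ if $\theta\notin\Z$. Choose a small $\varrho>0$ with $(2\varrho)^\theta>|r_0|$, and trivialize $\calC\to X$ along the annulus $\varrho/2\le|z|\le2\varrho$.

For $x'$ near $x$, integrate termwise the Laurent series of the $k$th root of $q/u_v$ on this annulus. The result is $H(z,x')+r(x')\log z$, holomorphic in $x'$, with $H(z,x)=z^\theta/\theta$ and $r(x)=r_0$. Here $z^{-\theta}H$ is single valued, and $r\equiv0$ if $\theta\notin\Z$. Since $z^\theta+r_0\ne0$, the implicit function theorem gives a unique small solution $\beta(z,x')$ of
\[ z^\theta e^{\theta\beta}/\theta+r(x')\beta=H(z,x'). \]
In the coordinate $\zeta=ze^\beta$ we then have, near $|\zeta|=\varrho$,
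\begin{equation}\label{eq:normal}
q=u_v(x')\,\big(\zeta^\theta+r(x')\big)^k(d\zeta/\zeta)^k .
\end{equation}

For $x'\in X^\circ$ this formula makes the disc $|\zeta|\le\varrho$ a cap, because the flat direction of its boundary turns at the rate $\theta\operatorname{Re}\big(\zeta^\theta/(\zeta^\theta+r)\big)<0$. Cut $C_{x'}$ along the circles $|\zeta|=\varrho$, one for each $h$. Keep the side $S_{x'}$ which specializes into $C_x^\perp$, and attach the discs $|\zeta|\le\varrho$. This gives a holomorphic family of stable pointed curves over a neighborhood $U_x$, with central fiber $C_x^\perp$. Over $U_x\cap X^\circ$ its fibers are completions of $(S_{x'},q)$, and they define $\rho_x$.

\smallskip
\textit{Growth.} The new family is pulled back from the versal deformation of $C_x^\perp$. We may choose the sections defining its scales to lie in $S_{x'}$, so that its scales are scales $u_v$ of the original family. The weights agree as well. Since $s\le b$, the minimum defining $\Phi_s$ near $x$ is attained, up to a bounded factor, using only vertices of $C_x^\perp$. Corollary~\ref{cor:functions} now gives
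\[ \max_i|f_i\circ\rho_x|\asymp\Phi_s^{-m}\qquad\text{near }x . \]
So the $f_i\circ\rho_x$ extend to sections generating $kmL_s$ near $x$.

\smallskip
\textit{Gluing.} Let $y\in Z$ be close to $x$. On $C_y$, the constructions at $x$ and at $y$ give two circles around each pole of $C_y^\perp$. Each bounds a disc containing no other special point. Repeat the construction at $y$ with circles lying inside both discs. For $x'\in X^\circ$ near $y$, this third bordered surface contains each of the first two, and the differences are annuli without zeros. Its completion is therefore a completion of both. By Lemma~\ref{lem:cap}, $\rho_x=\rho_y$ near $y$. Thus the germs of our sections agree along the compact set $Z$, and they glue on a neighborhood of it.
\end{proof}

We now pass from neighborhoods to all of $X$. Lifting sections from a thickening of the exceptional locus is a familiar method \cite{Kee,Bir}. We use Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}: if $A$ is an ample Cartier divisor on a projective variety, then for $n\gg0$ we have $H^1(nA+N)=0$ for every nef Cartier divisor $N$.

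\begin{theorem}\label{thm:semiample}
The divisor $L_s$ is semiample for all $0\le s\le w$.
\end{theorem}

\begin{proof}
We first show that $L_s$ is nef. Let $B\subset X$ be an irreducible curve. The piecewise affine function $s\mapsto L_s\cdot B$ is nonnegative at $0$ and at $w$. By Proposition~\ref{prop:local}, it is also nonnegative at each break $b$ with $B\subset\Supp F_b$. At every other break its slope drops by $F_b\cdot B\ge0$. So it is concave between consecutive points of the first two kinds, and hence nonnegative.

Let $b<b'$ be consecutive elements of the set consisting of $0$, $w$ and the breaks. Assume that $L_s$ is semiample for all $s\le b'$ close to $b'$, as holds for $b'=w$ by Lemma~\ref{lem:start}. We will prove that $L_s$ is semiample for $b<s<b'$ and, if $b>0$, for all $s\le b$ close to $b$. The theorem follows by descending induction.

For $s$ slightly less than $b'$, the semiample divisors $L_s$ vanish on the same curves. So they define the same morphism $\varphi\colon X\to Y$ with $\varphi_*\calO_X=\calO_Y$. By linearity, every $L_s$ with $b\le s\le b'$ descends to a nef class on $Y$. For $b<s<b'$ this class is a positive combination of an ample class and a nef class, so it is ample.

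Now suppose $b>0$. Put $F=F_b$ and $L_\pm=L_{b\pm\epsilon}$ for a small $\epsilon$. By \eqref{eq:break}, a curve $B$ contracted by $\varphi$ satisfies $\epsilon F\cdot B=-L_-\cdot B\le0$. Since the fibers of $\varphi$ are connected, a fiber that meets $\Supp F$ is contained in it. Near these fibers $L_-$ is semiample by Proposition~\ref{prop:local}. Away from them, $L_-$ equals $2L_b-L_+$, which is pulled back from $Y$. Hence $L_-$ is semiample over $Y$.

Let $\psi\colon X\to W$ be the resulting morphism over $Y$, with $\psi_*\calO_X=\calO_W$. The classes $L_+$, $L_-$ and $L_b$ descend to $W$. By \eqref{eq:break}, $F$ is then the pullback of an effective $\Q$-Cartier divisor on $W$. We keep the same names on $W$. There $L_++cL_-$ is ample for small $c>0$, so $L_++L_-$ is ample. For $s=b-u\epsilon$ with $0\le u<1$, we get
\[ L_s\sim A+\tfrac{1-u}{2}\,\epsilon F,\qquad\text{where } A=\tfrac{1-u}{2}(L_++L_-)+uL_-\ \text{ is ample.} \]
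Fix a large and divisible $n$, and let $E$ be the effective Cartier divisor $n\frac{1-u}2\epsilon F$ on $W$. For every positive multiple $m$ of $n$, Fujita's theorem gives
\[ H^1(W,mL_s-E)=H^1\big(W,nA+(m-n)L_s\big)=0 . \]
By Proposition~\ref{prop:local}, for suitable $m$ the bundle $mL_s$ is generated by holomorphic sections near $\psi^{-1}(E)$. These descend to a neighborhood of $E$ in $W$. Their restrictions to the projective scheme $E$ are algebraic, and by the vanishing above they lift to $W$. So $mL_s$ has no base point on $E$. Since $A$ is ample, the stable base locus of $L_s$ is contained in $E$, and it is therefore empty.
\end{proof}

\section{The base locus of $D_t$}

Let $\wt\phi_s\colon X\to\wt Y_s$ be the morphism with connected fibers and normal image defined by $L_s$. To obtain Theorem~\ref{thm:base} it remains to see that the last term of \eqref{eq:zariski} is fixed.

\begin{lemma}\label{lem:exc}
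For $0<s<w$, the morphism $\wt\phi_s$ is birational and contracts every component of $F_b$ for $b\ge s$.
\end{lemma}

\begin{proof}
For $s'$ slightly less than $w$, the divisor $L_{s'}\sim\pi^*D_{w-s'}$ is big. By concavity $L_s\ge(s/s')L_{s'}$ for $s\le s'$, so $L_s$ is big.

Let $G$ be a component of $F_b$, with $b\ge s$ chosen as small as possible for this $G$. We must show that $L_s|_G$ is not big. For $s<s'<b$, the divisor $L_{s'}$ is a positive combination of $L_s$ and $L_b$, plus an effective divisor not containing $G$. Since $L_b$ is nef, we may therefore assume that $s$ is close or equal to $b$.

By Proposition~\ref{prop:local}, a multiple of $L_s|_G$ is then pulled back under a map from $G$ to the closure of the image of $\calS^\perp/\C^*$ under $(f_i)$. Let $\chi^\top\ge1$ be the sum of $\chi_v$ over the vertices outside $C_x^\perp$, for $x\in G$. Then
\[ \dim\calS^\perp/\C^*=\chi-\chi^\top-1 . \]
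By \eqref{eq:dim} this is less than $\dim G$, unless $k=2$ and $\chi^\top=1$.

In that case a single vertex $v$ lies outside $C_x^\perp$, and $(g_v,n_v)$ is $(1,1)$ or $(0,3)$. Its half-edges satisfy $\sum\theta_h=1$, and those not on a loop have $\theta_h\ge\frac12$. So $C_v$ has arithmetic genus one, carries no zeros, and is attached at one node. On it, $q/u_v$ is the square of a generator of the dualizing sheaf. This square root persists on the one-holed tori cut off from nearby smooth fibers. By Stokes' theorem, $r(x')=0$ in \eqref{eq:normal}. This is a proper closed condition on $\calS^\perp$, since adding a differential with a triple pole changes the residue at a pole of order four. So the dimension of the image drops by one more, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Put $s=w-t$. By \eqref{eq:pi}, \eqref{eq:zariski} and Lemma~\ref{lem:kappa},
\[ \pi^*D_t\sim L_s+N_s,\qquad N_s=\sum_{b>s}(b-s)F_b . \]
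For $0<s<w$, Lemma~\ref{lem:exc} shows that $N_s$ is exceptional for $\wt\phi_s$. Hence, for divisible $m$,
\begin{equation}\label{eq:sections}
H^0(X,m\pi^*D_t)=H^0(X,mL_s).
\end{equation}
This is trivially true for $s=w$. It also holds for $s=0$, because $N_0$ is exceptional for $\wt\phi_\epsilon$.

Since $L_s$ is semiample, $\B(\pi^*D_t)=\Supp N_s$. A point lies in $\Supp N_s$ exactly when the vertices below its top level have total weight greater than $s$. By \eqref{eq:pi}, this means $T\circ\pi<t$.

Let $\wt P$ be the normalization of the coarse space of $P$ in $K$, and let $\Gamma$ be the Galois group. Sections on $X$ are the same as sections on $\wt P$. Taking norms under $\Gamma$ shows that $\B(\pi^*D_t)=\pi^{-1}\B(D_t)$, and so $\B(D_t)=\{T<t\}$.

By \eqref{eq:sections}, $D_t$ is big for $0<t<w$, and $D_w$ has Iitaka dimension zero. If $D_t$ had an effective multiple for some $t>w$, then $D_w$ would be big, being a positive combination of $D_t$ and the ample class $D_\epsilon$.
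\end{proof}

The next three examples test the theorem against independent computations for $k=1$.

\begin{example}\label{ex:teich}
A Teichm\"uller curve $B$ in the stratum of type $\mu$ satisfies $\kappa\cdot B=12\kappa_\mu\,(\eta\cdot B)$ and $\eta\cdot B>0$, by \cite{CM}. Hence $D_t\cdot B=(12\kappa_\mu-t)(\eta\cdot B)$. This number becomes negative exactly when the stratum enters the base locus.
\end{example}

\begin{example}\label{ex:tail}
Each top vertex has weight at least $1$, with equality for an elliptic tail. So $t_1=1$, and $D_t$ is semiample for $0\le t\le1$. Attach a pencil of plane cubics to a fixed curve of genus $g-1$, and take the differential supported on the cubic. This family $B$ has $\lambda=\eta=1$, $\delta_0=12$ and $\delta_1=-1$, so indeed $D_t\cdot B=1-t$. The canonical class $12\lambda-2\delta+g\eta$ of the stack $P$ has degree $g-10$ on $B$. For $g>10$, even the first contraction of our program is therefore not a Mori contraction.
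\end{example}

\begin{example}
For $g=2$ the values of $T$ are $1,2,\frac83,3$, and $\kappa=2\lambda+\delta_1$. The equation of $\P\ov{\calH}_2(2)$ is the binary sextic $f$ of the curve, and it has class $2\kappa-6\eta-\delta_1=2D_3-\delta_1$. The Hessian of $f$ has class
\[ 4\kappa-2\delta_1-2\lambda-8\eta=3D_{8/3}-\delta_1 . \]
It does not vanish at a simple root of $f$, so $\P\calH_2(2)$ is still outside the base locus at $t=\frac83$. The fourth transvectant $(f,f)_4$ has class $4\kappa-2\delta_1-4\lambda-4\eta=2D_2$. It does not vanish on $\delta_1$, where $f=x^3y^3$, so $\delta_1$ is not contained in the base locus at $t=2$. These are the two thresholds predicted by \eqref{eq:T}.
\end{example}

\section{The models $Y_t$ and the compactification $\mathcal A$}

In this last section we prove Theorems~\ref{thm:mmp} and~\ref{thm:BB}. We use one fact about the compactification $\Xi$ of the projectivized principal stratum, with labeled zeros, by multi-scale differentials (\cite{BCGGM} for $k=1$ and \cite{CMZ24} for $k=2$). Near a point with $\ell+1$ levels, $\Xi$ has a smooth orbifold chart in which the $\ell$ passages between consecutive levels persist along $\ell$ distinct coordinate hyperplanes.

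After blowing up, $X$ maps onto a component of the coarse space of $\Xi$, and the two notions of level agree. Let $\Xi_b\subset\Xi$ be the locus where some passage has total weight $b$ below it. At each point at most one passage has this property. So $\Xi_b$ is a smooth divisor in the orbifold $\Xi$, and its general points have two levels. By \eqref{eq:pi}, the breaks are therefore exactly the numbers $w-t_i$ with $0<i<r$.

\begin{proof}[Proof of Theorem~\ref{thm:mmp}]
Finite generation of a multigraded section ring can be checked on a Veronese subring of finite index. Consider $\wt R=\bigoplus_{a,b\ge0}H^0\big(X,\pi^*(a\kappa-b\eta)\big)$. By Theorem~\ref{thm:base} it is supported on the cone $kb\le wa$, which the rays $kb=t_ia$ cut into finitely many subcones. On each of them $L_s$ is affine in $s$. So by \eqref{eq:sections}, a Veronese subring of the corresponding part of $\wt R$ has the form $\bigoplus_{i,j\ge0}H^0(X,iL+jL')$ with $L$ and $L'$ semiample. Such a ring is finitely generated, by Zariski's lemma \cite[Lemma 2.8]{HK}. Hence $\wt R$ is finitely generated. A Veronese subring of $R$ is the ring of $\Gamma$-invariants in a Veronese subring of $\wt R$. So $R$ is finitely generated, and $Y_t=\wt Y_{w-t}/\Gamma$.

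\smallskip
(a) The map defined by a big divisor with finitely generated section ring is a birational contraction \cite[Lemma 1.6]{HK}. It is regular off the stable base locus and an open embedding off the augmented base locus. Subtracting a small multiple of $D_\epsilon$ from $D_t$ gives a multiple of $D_{t'}$ with $t'$ slightly larger than $t$. So the augmented base locus is $\{T\le t\}$. Its preimage in $X$ is the union of the $\Supp F_b$ with $b\ge w-t$. By Lemma~\ref{lem:exc}, every divisor contained in it is contracted.

\smallskip
(b) Between consecutive breaks, $L_s$ is a positive combination of the two semiample divisors at the ends. So $\wt Y_s$ is constant there and maps to the models at the ends. For $0<s<w$ all these models have function field $K$, so the morphisms between them are birational and $\Gamma$-equivariant. They therefore descend to the $Y_t$. On the model of an open interval, all the $D_t$ of that interval push forward to ample classes. Thus $\eta$ is $\Q$-Cartier there, and by linearity the class $D_{t_i}$ at an end is pulled back from $Y_{t_i}$. The claim follows from $D_{t_i\mp\epsilon}=D_{t_i}\pm\frac\epsilon k\eta$.

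\smallskip
(c) Put $s=w-t$. The preimage in $X$ of a stratum with $T=t$ lies in those connected components $Z$ of $\Supp F_s$ on which $C_x^\perp$ is a union of tails. For such a polar type $\kappa=0$. By Lemma~\ref{lem:kappa} the functions $f_i$ of Proposition~\ref{prop:local} are then proportional, so $\wt\phi_s(Z)$ is a point. The stratum thus has finite image in $Y_t$, and each of its connected components maps to a point.

Conversely, take two differentials on smooth curves with $T=t$ and the same image in $Y_t$. Using the action of $\Gamma$ on $\wt P$, lift them to points $x,x'\in\Supp F_s$ in one fiber of $\wt\phi_s$. By \eqref{eq:break} and nefness, every curve $B$ in this fiber has $F_s\cdot B\le0$. The fiber is connected, so it lies in $\Supp F_s$. The images of $x$ and $x'$ therefore lie in one connected component of $\Xi_s$, which is irreducible because $\Xi_s$ is smooth. In this component, consider the points whose part above the passage is a smooth curve of genus $g$. They form a Zariski open, hence connected, set which contains both images. On it the numbers of zeros in the tails are constant, so it maps into one connected component of one stratum.
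\end{proof}

The list of contracted divisors in the introduction follows from (a) by evaluating \eqref{eq:T} at general points. Along $\delta_0$ for $k=1$, and along every $\delta_i$ for $k=2$, the general differential has simple zeros and has poles of order $k$ at the node, so $T=w$. Along $\delta_i$ with $i\ge1$ for $k=1$, we get $T=\frac32(2g-4)+2=3g-4$.

\begin{proof}[Proof of Theorem~\ref{thm:BB}]
Let $E$ be the coarse total space of $\E$. The part of $R$ of degree $a$ is $H^0(E,a\kappa)$ for divisible $a$, and it is $\C$ for $a=0$. Let $\mathcal A=\Proj R$ for the grading by $a$. This is a normal projective variety, and the grading by $b$ gives it a $\C^*$-action.

The map $E\to\ov{M}_g$ is affine, so $\kappa$ is ample on $E$, and $E\to\mathcal A$ is an open embedding. Suppose its complement contained a prime divisor $G$. For large and divisible $a$, the sheaf $\calO_{\mathcal A}(a\kappa+G)$ would have more sections than $\calO_{\mathcal A}(a\kappa)$. This is impossible, because every section of $a\kappa$ on $E$ already belongs to $R$.

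An element of $R$ of bidegree $(a,b)$ is multiplied by $c^b$ when $q$ is replaced by $cq$. Let $q\ne0$ and $t=T(C,q)$. By Theorem~\ref{thm:base}, the largest value of $kb/a$ among the elements not vanishing at $(C,q)$ is $t$. So the homogeneous coordinates of $\lim_{c\to\infty}(C,cq)$ vanish unless $kb=ta$, and those with $kb=ta$ are the coordinates of $(C,q)$. Two differentials therefore have the same limit exactly when they have the same value $t$ of $T$ and the same image under the map defined by $D_t$. For $t<w$ we conclude by Theorem~\ref{thm:mmp}(c). For $t=w$ that map is constant, and the differentials on smooth curves with $T=w$ form the principal stratum, which is connected.
\end{proof}

\end{document}
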